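\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\id}{{\rm id}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\II}{I\!I}
\newcommand{\ma}{\mathbf a}
\newcommand{\mb}{\mathbf b}
\newcommand{\mc}{\mathbf c}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\rr}{\mathsf r}

\title{Real forms and free boundary minimal annuli in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is known that an embedded free boundary minimal annulus is rotationally symmetric when it lies in a Euclidean ball or in a hemisphere of $S^3$. In this paper we prove the same for the geodesic balls of $S^3$ of every radius $0<R<\pi$. We also prove rotational symmetry for minimal annuli in a hemisphere which meet the equator at a constant angle along two simple curves. The proof uses two kinds of real forms of one complex extended framing: an almost compact one on the whole annulus and an almost split one along each boundary curve. They force the periodic spectrum of the annulus to be real and, together with an area estimate, to have at most one open gap.
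\end{abstract}

\section{Introduction}
Our aim is to determine the embedded free boundary minimal annuli in the geodesic balls $B_R\subset S^3$ of all radii $0<R<\pi$, by means of real forms of their complex extended framings.

Two well known problems belong to this family. When $R\to0$, the rescaled ball becomes the Euclidean unit ball. There the question goes back to Nitsche \cite{Ni}, and Fraser and Li \cite{FL} conjectured that the critical catenoid is the only embedded example. After the work \cite{FS, KM} under spectral or symmetry assumptions, Parise and Zhu \cite{PZ} recently proved the conjecture; see also \cite{So}. Embeddedness cannot be dropped \cite{FHM}. When $R=\pi/2$, the annulus reflects to an embedded minimal torus, which is the Clifford torus by Brendle's solution of the Lawson conjecture \cite{Br}.

For the other radii the problem has, to our knowledge, remained open. It is discussed by Naff and Zhu \cite{NZ2}, together with a duality to capillary surfaces in a hemisphere. For $R<\pi/2$, rotational symmetry is known under an eigenvalue assumption \cite{LM2}, and Lima proved it for embedded annuli invariant under the point reflection at the center; see the account in \cite{DP}. Beyond the hemisphere the ball is not convex, and it may contain more than one rotational annulus \cite{dO, Pi}. There are also non-rotational free boundary annuli in balls of $S^3$ which are minimal but not embedded, and others which are embedded with nonzero constant mean curvature \cite{CFM}.

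In this paper we show that {\it for every $R\in(0,\pi)$, every embedded free boundary minimal annulus in $B_R$ is a surface of revolution} (Theorem \ref{thm:main}). No symmetry, index or area assumption is made, and the theorems of \cite{Br, PZ} are not used. By duality, {\it every capillary minimal annulus in a hemisphere with simple boundary curves is a surface of revolution, whatever the contact angle} (Corollary \ref{cor:cap}).

Our use of real forms resembles that of Kobayashi \cite{Ko}, whose terminology we follow. He obtains seven classes of real surfaces from one complex extended framing by imposing semi-linear involutions. These are of almost compact type, acting on the spectral parameter like $\lambda\mapsto1/\bar\lambda$, or of almost split type, acting like $\lambda\mapsto\bar\lambda$. In \cite{Ko} each surface carries one involution. A free boundary annulus carries three: an almost compact one everywhere, and an almost split one along each boundary curve. We use them as follows. {\bf 1.} Along a boundary curve the real form changes from $\mathfrak{su}(2)$ to $\mathfrak{sl}(2,\mathbb R)$ as the parameter moves. With the convexity of the curve, this makes the periodic spectrum real (Theorem \ref{thm:spec}). {\bf 2.} The product of the two boundary involutions attaches an integer $m_n$ to the $n$-th gap, $n\ge2$, and a trace formula relates $\sum nm_n$ to the area (Theorem \ref{thm:trace}). {\bf 3.} Embeddedness gives an area bound just strong enough to make every $m_n$ vanish, so that at most one gap is open (Theorem \ref{thm:onegap}). {\bf 4.} One open gap would produce two planes of symmetry, and these are excluded by a quadratic form.

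Several tools are borrowed. The boundary involutions and their product are Sklyanin's reflection matrices and double monodromy \cite{Sk}. Kilian and Smith \cite{KS} used them to show that free boundary annuli of nonzero constant mean curvature are of finite type; see also \cite{Ki}, and \cite{CFM2} for Serrin's problem. Our trace formula is a boundary version of Hitchin's residue formula for the energy of a harmonic torus \cite{Hi}, and the quasi-momentum is used as in \cite{MO}. The two-piece property is due to Ros \cite{Ro}, with free boundary versions in \cite{LM1, NZ1}. We prove it for all radii by a two-point function in the spirit of \cite{Br}, and deduce the radial graph property as in \cite{FS, KM}. Step 4 adapts an argument of Fraser and Schoen \cite{FS}. What is new is the way in which embeddedness controls the spectrum, in steps 1 to 3.

In more detail, Section \ref{sc:pre} sets up the geometry. Section \ref{ss:annuli} introduces coordinates, Section \ref{ss:radial} proves the area bound, and Section \ref{ss:frame} recalls the extended framing.

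Section \ref{sc:real} studies the real forms. The spectrum is located in Section \ref{ss:bdry}, the double monodromy is analyzed in Section \ref{ss:double}, and the trace formula is derived in Section \ref{ss:trace}.

In Section \ref{sc:rot} we count the open gaps (Section \ref{ss:gaps}) and prove the classification (Section \ref{ss:class}). Appendix \ref{app} lists the classical facts that we use.

\section{Preliminaries}\label{sc:pre}
This section collects the geometric facts about free boundary annuli. Throughout, $o\in S^3\subset\mathbb R^4$ and $R\in(0,\pi)$ are fixed, and
\[
s=\sin R,\qquad \kappa=\cot R,\qquad B_R=\{\pp\in S^3 \mid \langle \pp,o\rangle\ge\cos R\},\qquad S^2=S^3\cap o^\perp .
\]

\subsection{Free boundary minimal annuli in $S^3$}\label{ss:annuli}
Let $X:\Sigma\to S^3$ be a minimal immersion of a compact annulus, smooth up to the boundary, with unit normal $N$ and outward unit conormal $\nu$. We write $\varphi_v=\langle X,v\rangle$, $\varphi=\varphi_o$ and $h=\langle N,o\rangle$. A free boundary annulus in $B_R$ is one that lies in $B_R$ and satisfies
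\begin{equation}\label{eq:fb}
\varphi=\cos R\quad\mbox{and}\quad \nu=\kappa X-s^{-1}o\qquad\mbox{on }\partial\Sigma .
\end{equation}
In particular $h=0$ on $\partial\Sigma$.

\begin{Definition}
We call $X$ {\rm admissible} if it satisfies \eqref{eq:fb}, it is injective on each boundary component, and $h$ has no zero in the interior. It need not lie in $B_R$. We call $X$ {\rm rotational} if its image is invariant under all rotations about some great circle through $o$.
\end{Definition}

Let $X$ be admissible, or an embedded free boundary annulus. Then $X$ is not totally geodesic: otherwise $h\equiv0$, and the two boundary curves would cover the same circle. Differentiating \eqref{eq:fb} shows that the boundary curves are curvature lines. In a conformal coordinate $z=x+iy$ on $\Sigma=(\mathbb R/\ell\mathbb Z)\times[0,T]$, the Hopf differential is therefore a nonzero real multiple of $dz^2$. After scaling $z$ and choosing the sign of $N$, we have
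\begin{equation}\label{eq:forms}
I=f^2(dx^2+dy^2),\qquad \II=dx^2-dy^2,\qquad f=e^u .
\end{equation}
Put $y_0=0$, $y_1=T$, $\epsilon_0=-1$ and $\epsilon_1=1$. The Gau{\ss} equation and \eqref{eq:fb} give
\begin{equation}\label{eq:gauss}
u_{xx}+u_{yy}=f^{-2}-f^2,\qquad u_y=\epsilon_j\kappa f\quad\mbox{on }y=y_j .
\end{equation}

The curve $\gamma_j=s^{-1}(X-\cos R\,o)|_{y=y_j}$ is a simple closed curve in $S^2$. It has speed $f/s$, and geodesic curvature $sf^{-2}>0$ with respect to $N$. Its length and total geodesic curvature are
\[
L_j=\frac1s\int_0^\ell f(x,y_j)\,dx,\qquad K_j=\int_0^\ell\frac{dx}{f(x,y_j)} .
\]
By Appendix \ref{app:curves}, $\gamma_j$ bounds a convex disk $D_j$, into which $N$ points, and
\begin{equation}\label{eq:LK}
0<L_j<2\pi,\qquad 0<K_j<2\pi .
\end{equation}

\subsection{Radial graphs and the area bound}\label{ss:radial}
The following proposition is the only place where embeddedness of the interior is used.

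\begin{Proposition}\label{prop:adm}
An embedded free boundary minimal annulus in $B_R$ is admissible.
\end{Proposition}
\begin{proof}
We identify $\Sigma$ with its image. Let $v\perp o$ be a unit vector. We claim that $\{\varphi_v>0\}$ has at most one component. Suppose that $\Sigma_1$ and $\Sigma_2$ are two components, and consider
\[
Z(\pp,\qq)=\frac{1-\langle\pp,\qq\rangle}{\varphi_v(\pp)\varphi_v(\qq)}\qquad\mbox{on }\Sigma_1\times\Sigma_2 .
\]

The infimum of $Z$ is attained. Otherwise, along a minimizing sequence, $\pp$ and $\qq$ tend to a common zero $\rr$ of $\varphi_v$. If $d\varphi_v\neq0$ at $\rr$, then $\{\varphi_v>0\}$ is connected near $\rr$, which is impossible. (This also holds for $\rr\in\partial\Sigma$, where $\partial_\nu\varphi_v=\kappa\varphi_v=0$.) If $d\varphi_v=0$ at $\rr$, then $v=\pm N(\rr)$, and the Hessian of $\varphi_v$ is $\pm(dx^2-dy^2)$. So $\pp$ and $\qq$ lie in opposite sectors at $\rr$. Then $|\pp-\qq|$ is comparable to $d=\max(|\pp-\rr|,|\qq-\rr|)$, while $\varphi_v=O(d^2)$ at both points. Hence $Z\to\infty$, a contradiction.

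Let $c>0$ be the minimum, attained at $(\pp,\qq)$, and put $\Lambda=\id+c\,vv^t$. The function $1-\langle\Lambda\,\cdot\,,\,\cdot\,\rangle$ is nonnegative on $\Sigma_1\times\Sigma_2$ and vanishes at $(\pp,\qq)$. If $\pp\in\partial\Sigma$, its outward derivative at $\pp$ is $(\varphi(\qq)-\cos R)/s\ge0$, so this derivative is zero. The same holds for $\qq$. Thus $(\pp,\qq)$ is a critical point in all cases, which means that
\[
\Lambda\qq=\pp+tN(\pp),\qquad \Lambda\pp=\qq+t'N(\qq).
\]
Here $t^2=c'\varphi_v(\qq)^2>0$ and $t'^2=c'\varphi_v(\pp)^2>0$, with $c'=2c+c^2$.

For $a\in T_\pp\Sigma$, let $\hat a$ be the orthogonal projection of $\Lambda a$ to $T_\qq\Sigma$. We have
\[
\langle\Lambda a,\qq\rangle=0,\qquad t'\langle\Lambda a,N(\qq)\rangle=c'\langle a,v\rangle\varphi_v(\pp),\qquad |\Lambda a|^2=|a|^2+c'\langle a,v\rangle^2 .
\]
Hence $a\mapsto\hat a$ is an isometry. If both points lie on $\partial\Sigma$, it maps $\nu$ to $\nu$ by \eqref{eq:fb}. The Hessian at $(\pp,\qq)$ is the quadratic form
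\[
(a,b)\longmapsto|\hat a-b|^2-t\,\II(a,a)-t'\II(b,b).
\]
It is nonnegative on the vectors pointing into $\Sigma\times\Sigma$ and on their negatives. So it is nonnegative on the plane $b=\hat a$. Its trace on this plane is zero by minimality, so it vanishes there. Choose $a\ne0$ such that the form is nonnegative near $(a,\hat a)$; if both points lie on $\partial\Sigma$, take $a=-\nu$. Then $(a,\hat a)$ is in the kernel of the form. Pairing it with $(a',0)$ gives $\II(a,a')=0$ for all $a'$. This contradicts \eqref{eq:forms} and proves the claim.

Now suppose that $h(\rr)=0$ at an interior point, and take $v=N(\rr)$. Then $\varphi_v$ has a nondegenerate saddle at $\rr$ with value zero. Both $\{\varphi_v>0\}$ and $\{\varphi_v<0\}$ are connected. Hence there are two closed curves which meet only at $\rr$ and cross there. This cannot happen in an annulus.
\end{proof}

From now on $X$ is admissible. Then $X\neq\pm o$ everywhere, so the radial projection $\Pi=(X-\varphi\,o)/\sqrt{1-\varphi^2}:\Sigma\to S^2$ is defined. We set
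\[
W={\rm Area}(\Sigma)+\kappa\,{\rm Length}(\partial\Sigma).
\]

\begin{Proposition}\label{prop:area}
The map $\Pi$ is injective, and $W<8\pi$.
\end{Proposition}
\begin{proof}
The Jacobian of $\Pi$ is $|h|(1-\varphi^2)^{-3/2}$, so $\Pi$ is a local diffeomorphism in the interior. On $y=y_j$ we have $\Pi=\gamma_j$, $\Pi_y=0$ and $\langle\Pi_{yy},N\rangle=-1/s$. Hence $\Pi$ maps a collar of this boundary component homeomorphically onto a collar of $\gamma_j$ outside $D_j$. Gluing $D_0$ and $D_1$ to $\Sigma$, we obtain a local homeomorphism from a sphere to $S^2$, and therefore a homeomorphism. So $\Pi$ is injective and its image has area less than $4\pi$.

From $\Delta\varphi=-2\varphi$ and $|\nabla\varphi|^2=1-\varphi^2-h^2$ we get
\[
{\rm div}\,\frac{\varphi\nabla\varphi}{1-\varphi^2}=1-\frac{(1+\varphi^2)h^2}{(1-\varphi^2)^2}.
\]
The conormal component of this vector field is $-\kappa$. Since $h^2\le1-\varphi^2$,
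\[
W=\int_\Sigma\frac{(1+\varphi^2)h^2}{(1-\varphi^2)^2}\,dA\le2\int_\Sigma\frac{|h|}{(1-\varphi^2)^{3/2}}\,dA<8\pi . \qedhere
\]
\end{proof}

\subsection{The extended framing}\label{ss:frame}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and $J=i\sigma_2=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\lambda\in\mathbb C^*$ put
\[
A=\frac12\begin{pmatrix}iu_y&\lambda f+f^{-1}\\-\lambda^{-1}f-f^{-1}&-iu_y\end{pmatrix},\qquad
B=\frac i2\begin{pmatrix}-u_x&\lambda f-f^{-1}\\ \lambda^{-1}f-f^{-1}&u_x\end{pmatrix}.
\]
By \eqref{eq:gauss}, the system $F_x=AF$, $F_y=BF$, $F(0,0)=\id$ has a solution $F(x,y,\lambda)\in SL(2,\mathbb C)$ on the strip $\mathbb R\times[0,T]$, holomorphic in $\lambda$. This is the {\it extended framing}, written in untwisted form. For $|\lambda|=1$ it takes values in $SU(2)$, which is the almost compact real form. We set
\[
M=F(\ell,0),\qquad P=F(0,T),\qquad\mbox{so that}\quad F(x+\ell,y)=F(x,y)M .
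\]

Write $F_\pm=F|_{\lambda=\pm i}$. The map $F_-^{-1}F_+$ into $SU(2)=S^3$ has partial derivatives $fF_-^{-1}i\sigma_1F_+$ and $-fF_-^{-1}JF_+$. With the normal $-F_-^{-1}i\sigma_3F_+$, its fundamental forms are \eqref{eq:forms}. So it is congruent to $X$, and we identify the two maps. Then \eqref{eq:fb} reads
\begin{equation}\label{eq:center}
s\,F_-^{-1}(\kappa\,\id+\epsilon_jJ)F_+=o\qquad\mbox{on }y=y_j,\quad j=0,1 .
\end{equation}
We shall mostly use the parameters
\[
\mu=\frac s2(\lambda+\lambda^{-1}),\qquad k=\sqrt{\frac{\mu}{2s}} .
\]

\section{Real forms of the extended framing}\label{sc:real}
In this section we extract spectral data from an admissible annulus and prove a trace formula for them.

\subsection{Real forms along a boundary curve}\label{ss:bdry}
On $y=y_j$ we have $A=\alpha\ma+\beta\mb$, where
\[
\alpha=\frac f{2s},\qquad\beta=\frac1{2f},\qquad
\ma=s\begin{pmatrix}i\epsilon_j\kappa&\lambda\\-\lambda^{-1}&-i\epsilon_j\kappa\end{pmatrix},\qquad\mb=J .
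\]
These matrices satisfy
\begin{equation}\label{eq:cliff}
\ma^2=\mb^2=-\id,\qquad\ma\mb+\mb\ma=-2\mu\,\id .
\end{equation}
Put $\mc=\frac12[\ma,\mb]$. By \eqref{eq:cliff}, the span of $\id,\ma,\mb,\mc$ is closed under products, with structure constants in $\mathbb R[\mu]$. Hence the monodromy of
\begin{equation}\label{eq:bsys}
v'=(\alpha\ma+\beta\mb)v
\end{equation}
over $[x,x+\ell]$ has the form $\tau\,\id+\rho_1\ma+\rho_2\mb+\rho_3\mc$. The functions $\tau(\mu)$ and $\rho_i(x,\mu)$ are entire in $\mu$ and real for real $\mu$. {\it They are the same for every pair of traceless matrices satisfying \eqref{eq:cliff}}, so we may choose this pair as we like. Moreover,
\begin{equation}\label{eq:norm}
1-\tau^2=\rho_1^2+\rho_2^2+2\mu\rho_1\rho_2+(1-\mu^2)\rho_3^2 ,
\end{equation}
and $\ma,\mb,\mc$ is a basis of $\mathfrak{sl}(2,\mathbb C)$ if $\mu\ne\pm1$. Since $\tau=\frac12{\rm Tr}\,M$, it does not depend on $j$.

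\begin{Theorem}\label{thm:spec}
There are a number $\mu_0\le-1$ and compact intervals $I_2<I_3<\cdots$ in $(1,\infty)$, possibly reduced to points, with the following properties.
\begin{enumerate}
\item The zeros of $\tau^2-1$ in $\mathbb C$ are a simple zero at $\mu_0$, a double zero at $0$, and the endpoints of the $I_n$. If $I_n$ has positive length, its endpoints are simple zeros. If $I_n$ is a point, it is a double zero. At every double zero the monodromy is $\pm\id$.
\item There is a continuous function $p$ on $\{\im\mu\ge0\}$, holomorphic with $\im p>0$ in the interior, such that $\cos p=\tau$. We have $\re p=0$ on $(-\infty,\mu_0]$ and $\re p=n\pi$ on $I_n$. On the rest of the real axis, $p$ is real and increasing.
\item For $j=0,1$,
\[
p(-1)=\tfrac12|L_j-K_j|,\qquad p(0)=\pi,\qquad p(1)=\tfrac12(L_j+K_j)\in(\pi,2\pi).
\]
\end{enumerate}
\end{Theorem}
\begin{proof}
We drop the index $j$. First take $\ma=\left(\begin{smallmatrix}i&2\mu\\0&-i\end{smallmatrix}\right)$ and $\mb=J$. Eliminate $v_1$ and put $v_2=\sqrt\beta\,\psi$. This periodic change of variables does not depend on $\mu$. Since $2\mu\alpha\beta=k^2$, it turns \eqref{eq:bsys} into a Hill equation $\psi''+(k^2+V)\psi=0$, with a complex potential $V$ independent of $\mu$. By Appendix \ref{app:hill},
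\begin{equation}\label{eq:tau}
\tau=\cos k\ell+O(|k|^{-1}e^{\ell|\im k|}).
\end{equation}
Let $r_m$ be the value of $\mu$ at which $k\ell=(m+\frac12)\pi$. For large $m$, Rouch\'e's theorem shows that $\tau^2-1$ has exactly $2m+1$ zeros in $|\mu|<r_m$. We shall find all of them on the real axis.

Now take $\ma=\left(\begin{smallmatrix}0&t\\-1/t&0\end{smallmatrix}\right)$ and $\mb=J$, where $t+t^{-1}=2\mu$. The system lies in $\mathfrak{su}(2)$ for $|t|=1$, and in $\mathfrak{sl}(2,\mathbb R)$ for real $t$. At $t=\pm1$ it is commutative, and $\tau(\pm1)=\cos\frac12(L\pm K)$. Since $\tau\to\infty$ as $\mu\to-\infty$, there is a point $\mu_0\le-1$ with $\tau(\mu_0)=1$. At $t=i$ the system is the lift to $SU(2)$ of the Frenet equations of $\gamma$. So its monodromy is $-\id$ by Appendix \ref{app:curves}, and $\mu=0$ is a multiple zero by \eqref{eq:norm}.

For $t\ge1$ put $a_1=t\alpha+\beta$, $a_2=t^{-1}\alpha+\beta$ and $\tan\theta=\sqrt{a_2/a_1}\,v_1/v_2$. Then
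\[
\theta'=\sqrt{k^2+\alpha^2+\beta^2}+\tfrac14\bigl(\log(a_2/a_1)\bigr)'\sin2\theta .
\]
Let $\rot(\mu)$ be the rotation number of this equation (Appendix \ref{app:hill}). By \eqref{eq:LK}, $\rot(1)=\frac12(L+K)<2\pi$. The coefficient of $\sin2\theta$ is bounded in $C^1$ as $t\to\infty$, so one integration by parts gives $\rot=k\ell+O(1/k)$. For $2\le n\le m$, the set $I_n=\{\mu\in[1,r_m]\mid\rot(\mu)=n\pi\}$ is therefore a nonempty compact subset of $(1,r_m)$. Its minimum and maximum are zeros of $\tau^2-1$. If they coincide, this zero is multiple, since $\tau^2<1$ on both sides.

We have found $1+2+2(m-1)=2m+1$ zeros. Hence there are no others, the multiplicities are as stated, and each $I_n$ is an interval. Also $\rot(1)>\pi$, because the level $\rot=\pi$ would otherwise give a further zero. Let $I_n$ be a point, and suppose that the monodromy there is not $\pm\id$. Then some solution has $\theta(\ell)-\theta(0)\ne n\pi$. So $\rot\ge n\pi$ in a whole neighborhood of $I_n$, or $\rot\le n\pi$ in a whole neighborhood. But $\rot<n\pi$ to the left of $I_n$, and $\rot>n\pi$ to the right. This proves (1).

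On each of the intervals between $\mu_0,0,I_2,I_3,\dots$, the function $\tau$ takes every value $c\in(-1,1)$. For large $m$, by \eqref{eq:tau}, $\tau-c$ has exactly $m$ zeros in $|k|\ell<m\pi$. So each interval contains one simple zero of $\tau-c$, and there are no others. In particular $\tau\notin[-1,1]$ off the real axis. Continue $p=\arccos\tau\in(0,\pi)$ from $(\mu_0,0)$ to the upper half-plane. There $\im p$ has no zero, and it is positive because $p$ increases on $(\mu_0,0)$. It follows that $p$ increases wherever $\tau^2<1$, while $\re p$ is locally constant where $\tau^2>1$. This gives (2), and (3) follows from the values $\tau(\pm1)$.
\end{proof}

We call $I_n$ an {\it open gap} if it has positive length, and a {\it closed gap} otherwise. By \eqref{eq:LK},
\begin{equation}\label{eq:psum}
p(1)+p(-1)=\max(L_j,K_j)<2\pi .
\end{equation}

\subsection{The double monodromy}\label{ss:double}
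For a matrix function of $\lambda$, write $Y^\dagger(\lambda)=\overline{Y(\bar\lambda)}{}^t$. Put
\[
H_j=\kappa\,\id-\frac{\epsilon_j}2(\lambda-\lambda^{-1})\,iJ,\qquad\mbox{so that}\quad H_j^\dagger=H_j,\quad\det H_j=\frac{1-\mu^2}{s^2}.
\]
A direct computation gives $A^\dagger H_j+H_jA=0$ on $y=y_j$. Thus, along this curve, $A$ is fixed by the almost split involution $Y\mapsto-H_j^{-1}Y^\dagger H_j$, and $F^\dagger H_jF$ is constant. Both $H_0$ and $P^\dagger H_1P$ are therefore invariant under $Y\mapsto M^\dagger YM$. Hence the {\it double monodromy}
\[
C=H_0^{-1}P^\dagger H_1P
\]
commutes with $M$, and $\det C=1$. If $\kappa\ne0$, then $C$ has at most simple poles over $\mu=\pm1$ and no other poles. If $\kappa=0$, we cancel the common scalar factor and take $H_j=-\epsilon_j\,iJ$. Then $C$ is holomorphic on $\mathbb C^*$.

Let $S=[-s,s]$, with halves $S_1=[0,s]$ and $S_{-1}=[-s,0]$. Let $\Omega$ be the complement in $\mathbb C$ of $(-\infty,\mu_0]$, of $S$ and of the open gaps, endpoints included. On $\Omega$ we take the branch $|\lambda|>1$, and we extend $p$ by $p(\bar\mu)=\overline{p(\mu)}$. Values on $\partial\Omega$ are limits from above.

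Let $\eta(\mu)$ be the eigenvalue of $C$ on the eigenline of $M$ with eigenvalue $e^{-ip}$. We can write $C=\chi\,\id+\tilde\chi\,(M-\tau\,\id)$, with $\chi$ and $\tilde\chi$ meromorphic in $\lambda$. Then
\[
\eta=\chi-i\tilde\chi\sin p,\qquad \eta+\eta^{-1}=2\chi={\rm Tr}\,C .
\]
So $\eta$ is meromorphic on $\Omega$. Near a boundary point it is meromorphic in a local coordinate or in its square root. It is finite and nonzero, except possibly at $\mu=\pm1$.

A {\it Bloch solution} is a nonzero solution $\Psi=Fv$ with $v$ in the above eigenline. If $\Psi$ and $\tilde\Psi$ are Bloch solutions at $\mu$ and $\bar\mu$, and $*$ denotes the conjugate transpose, then
\begin{equation}\label{eq:ratio}
(\tilde\Psi^*H_1\Psi)(x,T)=\eta\cdot(\tilde\Psi^*H_0\Psi)(x,0)\qquad\mbox{for every }x .
\end{equation}

\begin{Proposition}\label{prop:eta}
The function $\eta$ has the following properties.
\begin{enumerate}
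\item It is real on $\Omega\cap\mathbb R$, and $|\eta|=1$ on $\partial\Omega$.
\item Its only possible zeros and poles are the points $e=\pm1$ that lie in $\Omega$. Its order $\delta_e$ at such a point is $-1$, $0$ or $1$. (We put $\delta_e=0$ if $e\notin\Omega$.)
\item If $\kappa\ne0$, then $\eta(-s)=\eta(0)=\eta(s)=1$.
\item $\eta<0$ on $(1,\min I_2)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\lambda$ be real and $\mu\ne\pm1$. Then $M$ is unitary and $C$ is self-adjoint for the nondegenerate Hermitian form $H_0$. If $\tau^2<1$, the eigenlines of $M$ are orthogonal and hence not null, so $\eta$ is real. If $\tau^2>1$, they are null and dually paired. Then the two eigenvalues of $C$ are conjugate, so $|\eta|=1$.

If $|\lambda|=1$, then $P$ and $P^\dagger$ lie in $SU(2)$. Also $H_0$ and $H_1$ are multiples of elements of $SU(2)$ by a common factor. So $C\in SU(2)$, and $|\eta|=1$ on $S$. If $\mu_0=-1$, then $\eta$ has no zero or pole there, since it is unimodular to the left. This proves (1). Assertion (2) holds because $\chi$ has at most simple poles.

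At $\lambda=\pm1$ we have $H_j=\kappa\,\id$ and $P^\dagger=P^{-1}$, so $C=\id$. At $\lambda=i$ the equality $C=\id$ is \eqref{eq:center}. This proves (3).

For (4), first let $\kappa\ne0$. At $\mu=1$ we have $\lambda=s^{-1}+|\kappa|$. The kernel of $H_j$ is spanned by $v=(1,\iota)^t$, where $\iota=-i\epsilon_j\,{\rm sgn}\,\kappa$, and $\ma v=\mb v=\iota v$. Thus this kernel is the eigenline of the monodromy along $y=y_j$ with eigenvalue $e^{\iota p(1)}$. Since $p(1)\notin\pi\mathbb Z$, the Bloch solution lies in the kernel for ex\-act\-ly one $j$. For real $\mu$ near $1$, the two eigenlines are $H_j$-orthogonal, and $\det H_j$ has a simple zero. So the $H_j$-norm of the eigenline through the kernel has a simple zero, and that of the other eigenline does not vanish. By \eqref{eq:ratio}, $\delta_1=\pm1$. Since $\eta(s)=1$, the function $\eta$ is positive on $(s,1)$ and negative on $(1,\min I_2)$.

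If $\kappa=0$, then $\ma=\mb=J$ at $\lambda=1$, and $J\Psi=-i\Psi$ on both boundary curves. Since $H_1=-H_0$, \eqref{eq:ratio} gives $\eta(1)<0$, and (4) follows again.
\end{proof}

\subsection{The trace formula}\label{ss:trace}
We first determine the behavior of $p$ and $\eta$ at infinity. Here $\re k\ge0$ and $\lambda=4k^2+O(k^{-2})$.

\begin{Lemma}\label{lem:asym}
Only finitely many gaps are open. For large $|k|$ there are convergent Laurent expansions with real coefficients
\[
p=\ell k+\frac{p_1}k+O(k^{-3}),\qquad\eta=-\exp\Bigl(2Tk+\frac{q_1}k+O(k^{-3})\Bigr),
\]
and $2Tp_1-\ell q_1=W$.
\end{Lemma}
\begin{proof}
Write a solution as $\Psi=\psi\,(f^{1/2}\zeta,f^{-1/2})^t$. The system becomes
\[
\zeta_x=\tfrac12(\lambda+f^{-2})-2u_z\zeta+\tfrac12(1+\lambda^{-1}f^2)\zeta^2,
\]
\[
\frac{\psi_x}\psi=u_z-\frac\zeta2-\frac{f^2\zeta}{2\lambda},\qquad
\frac{\psi_y}\psi=i\Bigl(u_z-\frac\zeta2+\frac{f^2\zeta}{2\lambda}\Bigr),
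\]
together with an equation for $\zeta_y$ which we do not need. Let $k\to\infty$ along the rays $\arg k=\pm\pi/8$, and put $w=u_{zz}+u_z^2$. By \eqref{eq:gauss}, the substitution $\zeta=2ik+2u_z-iw/k+\zeta_1$ gives
\[
(\partial_x-2ik)\zeta_1=O(1)\zeta_1+O(1)\zeta_1^2+O(1/k).
\]
On continuous periodic functions, the inverse of $\partial_x-2ik$ has norm at most $1/(2|\im k|)$. By the contraction principle, each horizontal line carries a periodic solution with $\zeta_1=O(k^{-2})$, uniformly in $y$. It spans the eigenline of the monodromy whose eigenvalue is asymptotic to $e^{-ik\ell}$. By its modulus, this eigenvalue is $e^{-ip}$. So these solutions describe the Bloch solution on the whole strip, and
\begin{equation}\label{eq:wkb}
\frac{\psi_x}\psi=-ik+\frac{i(2w-f^2)}{4k}+O(k^{-2}),\qquad
\frac{\psi_y}\psi=k-\frac{2w+f^2}{4k}+O(k^{-2}).
\end{equation}

Let $\tilde\Psi$ be the Bloch solution at $\bar k$, and let $\tilde\psi$ be the complex conjugate of its function $\psi$. Then
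\[
\tilde\Psi^*\Psi=\tilde\psi\psi\,(4fk^2+O(k)),\qquad\tilde\Psi^*iJ\Psi=\tilde\psi\psi\,(4k-2u_y+O(1/k)).
\]
On $y=y_j$, up to the common factor cancelled when $\kappa=0$, this gives
\[
\tilde\Psi^*H_j\Psi=-8\epsilon_jk^3\,\tilde\psi\psi\,\bigl(1-\epsilon_j\kappa f/k+O(k^{-2})\bigr).
\]
By \eqref{eq:ratio} and \eqref{eq:wkb}, the stated expansions hold on the two rays with errors $O(k^{-2})$, the first one modulo $2\pi$. For every $y$ and every $x$, respectively,
\[
p_1=-\frac14\int_0^\ell(2w-f^2)\,dx,\qquad
q_1=-\frac12\int_0^T(2\re w+f^2)\,dy-\kappa\bigl(f(x,0)+f(x,T)\bigr).
\]

The function $e^{-2Tk}\chi$ tends to $-\frac12$ on both rays. Between them it is $O(e^{c|k|^2})$, by Gronwall's inequality. By the Phragm\'en--Lindel\"of theorem, it tends to $-\frac12$ throughout the sector. Since $|\chi|\le1$ on the open gaps, there are finitely many of them.

For large $|k|$, the functions $\re p$ and $\log|\eta|$ are now harmonic in $\re k>0$. They are symmetric about the real axis and vanish on the imaginary axis. We extend them by reflection. Since $\im p=O(|k|)$ and $\log|\eta|=O(|k|^2)$, both $p$ and $\log\eta$ are given by odd Laurent series with real coefficients, the latter up to a constant. Their coefficients are those found on the rays. Finally, integrate the formula for $p_1$ in $y$ and that for $q_1$ in $x$, and take real parts. The terms with $w$ cancel, and $2Tp_1-\ell q_1=W$.
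\end{proof}

Put $G=\log|\eta|$. This function is symmetric about the real axis and vanishes on $\partial\Omega$. On $S$ and on the open gaps we define the signed measure
\[
d\sigma=-d\arg\eta=\frac{\partial G}{\partial\im\mu}\,d\mu .
\]
In the interior of each of these intervals its density is real analytic, and it is not identically zero because $\eta$ is not constant. Define $m_n$ by $\sigma(I_n)=\pi m_n$, with $m_n=0$ for closed gaps.

\begin{Theorem}\label{thm:trace}
The numbers $m_n$ are integers, and $\sum m_n$ is even. If $\kappa\ne0$, then $\sigma(S_1)$ and $\sigma(S_{-1})$ lie in $2\pi\mathbb Z$. Moreover,
\begin{equation}\label{eq:trace}
\pi^2\sum_{n\ge2}nm_n+\int_Sp\,d\sigma+\pi\sum_{e=\pm1}\delta_e\,p(e)=\frac\pi2\,W .
\end{equation}
\end{Theorem}
\begin{proof}
At an endpoint of an open gap, $\eta$ is real and unimodular. So $m_n\in\mathbb Z$, and the sign of $\eta$ changes by $(-1)^{m_n}$ across $I_n$. By Proposition \ref{prop:eta}\,(4) and Lemma \ref{lem:asym}, $\eta$ is negative before the first open gap and after the last. Hence $\sum m_n$ is even. The assertion on $S_{\pm1}$ follows from Proposition \ref{prop:eta}\,(3).

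Integrate $p\,d\log\eta$ around a large half-disk in the upper half-plane, indented at the zeros and poles of $\eta$, and take imaginary parts. The form is real on $\Omega\cap\mathbb R$ and on $(-\infty,\mu_0)$. The interval $S$ contributes $-\int_Sp\,d\sigma$, and $I_n$ contributes $-\pi^2nm_n$. The indentation at $e$ contributes $-\pi\delta_ep(e)$ in the limit. On the large arc, $\arg k$ runs from $0$ to $\pi/2$, and
\[
p\,d\log\eta=\bigl(2T\ell k+W/k+O(k^{-3})\bigr)\,dk .
\]
So the arc contributes $\pi W/2$ in the limit. The sum of these contributions is zero.
\end{proof}

\begin{Remark}
For half of the Clifford torus we have $\kappa=0$, $f=1$, $\ell=\sqrt2\,\pi$ and $T=\pi/\sqrt2$, and no gap is open. For $\lambda=e^{i\theta}$ one finds $p=\ell\cos\frac\theta2$ and $d\sigma=T\cos\frac\theta2\,|d\theta|$. Both sides of \eqref{eq:trace} equal $\pi^3/2$.
\end{Remark}

\section{Rotational symmetry}\label{sc:rot}
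We now combine the trace formula with the area bound, and then return to the geometry of the annulus.

\subsection{The number of open gaps}\label{ss:gaps}
Let $\mathcal N=\{e\mid\delta_e=1\}$ and $\mathcal P=\{e\mid\delta_e=-1\}$ be the subsets of $\{1,-1\}$ on which $G=-\infty$ and $G=+\infty$. Both are empty if $\kappa=0$. For $e\in\mathcal N\cup\mathcal P$, let $G_e$ and $\omega_e$ be the Green function and the harmonic measure of $\Omega$ at $e$ (Appendix \ref{app:pot}).

The function $G+\sum\delta_eG_e$ is harmonic in $\Omega$ and vanishes on $\partial\Omega$. It equals $2T\re k+O(1)$ at infinity, so it is positive. By the Hopf lemma,
\begin{equation}\label{eq:lower}
\sigma+\pi\sum_{e\in\mathcal N}\omega_e\quad\mbox{has positive density on $S$ and on the open gaps.}
\end{equation}
In the same way $\re p$ is a nonnegative harmonic function in $\Omega$. Hence
\begin{equation}\label{eq:poisson}
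\int_{\partial\Omega}\re p\;d\omega_e\le p(e).
\end{equation}
An interior point of $S$ or of an open gap is called {\it negative} if the density of $\sigma$ is negative there.

\begin{Lemma}\label{lem:enclose}
Let $t$ be a negative point. Then there is an $e\in\mathcal N$ such that $\sigma\le\pi\sum\omega_{e'}$ between $e$ and $t$. Here the sum runs over those $e'\in\mathcal P$ that lie between $e$ and $t$.
\end{Lemma}
\begin{proof}
The points just above $t$ lie in one component of $\{G<0\}$. This component contains some $e\in\mathcal N$. Otherwise $G$ would be harmonic and bounded below on it, with zero boundary values, against the minimum principle. Join $t$ to $e$ by a path on which $G<0$ except at $t$. By symmetry, we may fold the path into the closed upper half-plane.

The path and its mirror image form a closed curve. A real point off this curve has nonzero winding number exactly when it lies between $e$ and $t$. Let $O$ be the bounded open set of points with nonzero winding number. The function $G-\sum G_{e'}$ is subharmonic in $O\cap\Omega$ and nonpositive on the boundary of this set. So it is nonpositive inside. Taking normal derivatives along $O\cap\partial\Omega$ proves the lemma.
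\end{proof}

\begin{Lemma}\label{lem:slit}
If $e\in\mathcal P$, then $\sigma\ge0$ on $S_e$ and $\sigma(S_e)\ge2\pi$. In all cases,
\begin{equation}\label{eq:slit}
\int_Sp\,d\sigma+\pi\sum_{e=\pm1}\delta_e\,p(e)\ge0 .
\end{equation}
\end{Lemma}
\begin{proof}
Let $e\in\mathcal P$, so that $\kappa\neq0$. Suppose that $S_e$ contains a negative point. By Lemma \ref{lem:enclose}, $\mathcal N=\{-e\}$ and $\sigma\le0$ on $S_{-e}$. Hence $\sigma(S_{-e})<0$. But $\sigma(S_{-e})>-\pi$ by \eqref{eq:lower}, and this number lies in $2\pi\mathbb Z$. This is a contradiction. So $\sigma\ge0$ on $S_e$, and $\sigma(S_e)$ is a positive multiple of $2\pi$.

On $S_1$ we have $p\ge\pi>p(1)/2$, and on $S_{-1}$ we have $p\ge p(-1)$. Therefore $\int_{S_e}p\,d\sigma\ge\pi p(e)$ for each $e\in\mathcal P$. By \eqref{eq:lower} and \eqref{eq:poisson}, the integral over the rest of $S$ is at least $-\pi\sum_{e\in\mathcal N}p(e)$. Adding these bounds gives \eqref{eq:slit}.
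\end{proof}

\begin{Theorem}\label{thm:onegap}
An admissible annulus has at most one open gap.
\end{Theorem}
\begin{proof}
On an open gap, $\re p\ge2\pi$. So \eqref{eq:lower}, \eqref{eq:poisson} and \eqref{eq:psum} give
\[
m_n>-\sum_{e\in\mathcal N}\omega_e(I_n)\ge-\frac{p(1)+p(-1)}{2\pi}>-1 .
\]
Hence $m_n\ge0$. By \eqref{eq:trace}, \eqref{eq:slit} and Proposition \ref{prop:area},
\[
2\sum_{n\ge2}m_n\le\sum_{n\ge2}nm_n\le\frac W{2\pi}<4 .
\]
Since $\sum m_n$ is even, all $m_n$ vanish. So the density of $\sigma$ takes both signs on every open gap.

Let $t$ be a negative point in the last open gap, and apply Lemma \ref{lem:enclose}. If $1\in\mathcal P$, then $e=-1$ and $\sigma(S_1)\le\pi\omega_1(S_1)\le\pi$, which contradicts Lemma \ref{lem:slit}. So no point of $\mathcal P$ lies between $e$ and $t$. Then $\sigma\le0$ on every earlier open gap, and hence there is none.
\end{proof}

\subsection{The classification}\label{ss:class}
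We first turn Theorem \ref{thm:onegap} into a differential equation along a boundary curve.

\begin{Lemma}\label{lem:ode}
The function $u(\cdot,0)$ is constant or solves an autonomous equation $u''=\Phi(u)$, where $\Phi$ is smooth.
\end{Lemma}
\begin{proof}
Let $g\le1$ be the number of open gaps. Let $r(\mu)$ be the monic polynomial of degree $2g+1$ whose roots are the simple zeros of $\tau^2-1$. Then $1-\tau^2=d^2r$, where $d$ is entire, with simple zeros at $0$ and at the closed gaps. The $\rho_i$ vanish at these points by Theorem \ref{thm:spec}\,(1). So the functions $\xi_i=\rho_i/d$ are entire in $\mu$.

On the circles $|\mu|=r_m$ we have $|1-\tau^2|\ge c\,e^{2\ell|\im k|}$. By Appendix \ref{app:hill}, the $\rho_i$ are bounded there by $e^{\ell|\im k|}$ times a fixed power of $|\mu|$. Hence the $\xi_i$ are polynomials in $\mu$, of degree bounded independently of $x$.

The monodromy based at $x$ satisfies $Y'=[\alpha\ma+\beta\mb,Y]$. With \eqref{eq:cliff} and \eqref{eq:norm}, this gives
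\begin{gather*}
\xi_1'=2(\mu\alpha+\beta)\xi_3,\qquad\xi_2'=-2(\alpha+\mu\beta)\xi_3,\qquad\xi_3'=2(\alpha\xi_2-\beta\xi_1),\\
\xi_1^2+\xi_2^2+2\mu\xi_1\xi_2+(1-\mu^2)\xi_3^2=r .
\end{gather*}
Let $n$ be the largest degree of $\xi_1$ and $\xi_2$. By the first equation, $\deg\xi_3<n$. By the third, the coefficients of $\mu^n$ in $\xi_1$ and $\xi_2$ are $c\alpha$ and $c\beta$ for some function $c(x)$. Since $\alpha\beta$ is constant, the last equation shows that $n=g$ and that $c$ is a nonzero constant. We divide the $\xi_i$ by $c$.

If $g=0$, then $\xi_3=0$ and $\alpha'=0$. If $g=1$, then $\alpha'=u'\alpha$ and $\beta'=-u'\beta$ yield
\[
\xi_3=\tfrac12u',\qquad\xi_1=\mu\alpha-\beta+c_1,\qquad\xi_2=\mu\beta-\alpha+c_2,
\]
with constants $c_1$ and $c_2$. The third equation becomes $u''=4(\beta^2-\alpha^2+c_2\alpha-c_1\beta)$. Its real part has the required form.
\end{proof}

\begin{Theorem}\label{thm:adm}
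Every admissible minimal annulus is rotational.
\end{Theorem}
\begin{proof}
Suppose that $u(\cdot,0)$ is invariant under a reflection or translation $\phi$ of the $x$-axis. By \eqref{eq:gauss}, $u$ and $u\circ\phi$ solve the same elliptic equation with the same Cauchy data on $y=0$. So they agree, by unique continuation. By Bonnet's theorem, $X\circ\phi=OX$ for some $O\in O(4)$, and $O$ fixes $o$ by \eqref{eq:fb}. If $u(\cdot,0)$ is constant, the translations thus give a one-parameter group of rotations fixing $o$, and $X$ is rotational.

Assume that $u(\cdot,0)$ is not constant. By Lemma \ref{lem:ode}, it is even about each of its critical points, and these are equally spaced. By the four vertex theorem for $\gamma_0$, their number is $2n$ with $n\ge2$. Let $x_1,x_2$ be two consecutive ones. Then
\[
X(2x_i-x,y)=O_iX(x,y),
\]
where $O_i$ is the reflection with unit normal $v_i=(X_x/f)(x_i,0)\perp o$. The product $O_2O_1$ corresponds to the translation by $\ell/n$. It has order $n$, because $X$ spans $\mathbb R^4$ and $\gamma_0$ is simple. So $v_1$ and $v_2$ span a plane $E\subset o^\perp$.

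Consider the quadratic form
\[
Q(\psi)=\int_\Sigma(|\nabla\psi|^2-2\psi^2)\,dA-\kappa\int_{\partial\Sigma}\psi^2 .
\]
The function $\varphi_{v_i}$ satisfies $\Delta\varphi_{v_i}=-2\varphi_{v_i}$ in $\Sigma$ and $\partial_\nu\varphi_{v_i}=\kappa\varphi_{v_i}$ on $\partial\Sigma$. Since $\Pi$ is injective, $\varphi_{v_i}$ vanishes only on the two segments fixed by $x\mapsto2x_i-x$. It vanishes to first order there, because $X_x=\pm fv_i$ on these segments. If $\psi$ is smooth and odd about $x_i$, then $\psi/\varphi_{v_i}$ is smooth, and integration by parts gives
\begin{equation}\label{eq:odd}
Q(\psi)=\int_\Sigma\varphi_{v_i}^2\,\bigl|\nabla(\psi/\varphi_{v_i})\bigr|^2\,dA\ge0 .
\end{equation}

Put $V=X_x$, and define a quadratic form on $\mathbb R^4$ by $\mathcal Q(v)=Q(\langle V,v\rangle)$. Differentiate $X_{xx}+X_{yy}=-2f^2X$ and \eqref{eq:fb} in $x$. This gives $\langle V,\Delta V\rangle=-2|V|^2$ in $\Sigma$ and $\langle V,\partial_\nu V\rangle=\kappa|V|^2$ on $\partial\Sigma$. Hence $\mathcal Q$ has trace zero.

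If $O_iv=v$, then $\langle V,v\rangle$ is odd about $x_i$, so $\mathcal Q(v)\ge0$. In particular $\mathcal Q\ge0$ on $E^\perp$ and on the two mirror lines in $E$. If $n=2$, these lines are orthogonal. If $n\ge3$, then $\mathcal Q|_E$ is a multiple of the inner product, being invariant under $O_2O_1$. In both cases $\mathcal Q|_E$ has nonnegative trace. It follows that $\mathcal Q=0$ on $E^\perp$.

Let $v\in E^\perp$. By \eqref{eq:odd}, $\langle V,v\rangle$ is a constant multiple of both $\varphi_{v_1}$ and $\varphi_{v_2}$, and so it is zero. Thus $\gamma_0$ lies in a plane and is a circle. Its curvature $sf^{-2}$ is then constant, against our assumption.
\end{proof}

Together with Proposition \ref{prop:adm}, this yields the main result.

\begin{Theorem}\label{thm:main}
Let $0<R<\pi$. Every embedded free boundary minimal annulus in the geodesic ball $B_R\subset S^3$ is invariant under the rotations about a great circle through the center.
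\end{Theorem}

Since admissible annuli need not be embedded or lie in the ball, Theorem \ref{thm:adm} also applies to the dual problem of \cite{NZ2}.

\begin{Corollary}\label{cor:cap}
Let $Y:\Sigma\to S^3$ be a minimal immersion of a compact annulus, with $\langle Y,o\rangle>0$ in the interior and $\langle Y,o\rangle=0$ on $\partial\Sigma$. Assume that $Y$ is injective on each boundary component. Assume also that a continuous unit normal $X$ of $Y$ satisfies $\langle X,o\rangle=\cos R$ on all of $\partial\Sigma$, for some $R\in(0,\pi)$. Then $Y$ is rotational.
\end{Corollary}
\begin{proof}
The immersion $Y$ is not totally geodesic, since an annulus cannot cover a closed disk. Its boundary curves are curvature lines, because the contact angle is constant. So we may assume that $Y$ has fundamental forms \eqref{eq:forms}, after replacing $(X,R)$ by $(-X,\pi-R)$ if necessary. Then $X_x=-f^{-2}Y_x$ and $X_y=f^{-2}Y_y$. Hence $X$ is a minimal immersion, the polar of $Y$ \cite{La}. It has normal $Y$ and the same outward conormal $\nu$ as $Y$.

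On $\partial\Sigma$ we have $o=\cos R\,X-s\nu$, which is \eqref{eq:fb}. In the interior, $h=\langle Y,o\rangle>0$. Each boundary curve of $Y$ is a simple curve in $S^2$ with unit normal $s^{-1}(X-\cos R\,o)$ and with nonzero geodesic curvature. By Appendix \ref{app:curves}, this normal traces a simple curve. So $X$ is admissible and hence rotational, and so is its polar $Y$.
\end{proof}

\begin{Remark}
Equivalently, a capillary minimal cone in a half-space of $\mathbb R^4$ is rotationally symmetric if its link is an annulus with simple boundary curves. Theorem \ref{thm:main} reduces the classification in $B_R$ to the ordinary differential equation for the profile curve. It does not assert that a given ball contains exactly one rotational annulus; for that question see \cite{dO, Pi}.
\end{Remark}

\appendix
\section{Basic facts on curves, periodic equations and harmonic measure}\label{app}

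\subsection{Spherical curves}\label{app:curves}
A smooth simple closed curve in $S^2$ with positive geodesic curvature bounds a strictly convex disk $D$ in an open hemisphere. Its length is less than $2\pi$, its total geodesic curvature is $2\pi-{\rm Area}(D)$, and its unit normal traces a simple curve. Its geodesic curvature has at least four critical points. It is regularly homotopic to a circle traversed once, so the lift of its Frenet frame to $SU(2)$ changes sign after one period. See \cite{Li} for regular homotopies of such curves.

\subsection{Periodic linear equations}\label{app:hill}
Let $V$ be a continuous, $\ell$-periodic, complex function. As $|k|\to\infty$, the monodromy matrix of $\psi''+(k^2+V)\psi=0$ has entries $O(|k|e^{\ell|\im k|})$, uniformly in the base point. Half of its trace is $\cos k\ell+O(|k|^{-1}e^{\ell|\im k|})$; see \cite[Chapter 1]{PT}.

For an $\ell$-periodic system in $\mathfrak{sl}(2,\mathbb R)$, let $\theta$ be a continuous polar angle of a nonzero solution. The rotation number $\rot=\lim_{m\to\infty}\theta(m\ell)/m$ exists. It does not depend on the solution, and it depends continuously on the system. It lies in $\pi\mathbb Z$ exactly when the half trace $\tau$ of the monodromy satisfies $|\tau|\ge1$, and $\cos(\rot)=\tau$ when $|\tau|\le1$. If one solution has $\theta(\ell)-\theta(0)\ge n\pi$, then $\rot\ge n\pi$; the same holds with both inequalities reversed. See \cite[Chapter 11]{KH}.

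\subsection{Harmonic measure}\label{app:pot}
Let $\Omega$ be the complement in $\mathbb C$ of finitely many closed real intervals of positive length, one of which is a half-line. Suppose that a harmonic function on an open subset of $\Omega$ is bounded below and has nonnegative lower limits at all finite boundary points. Then it is nonnegative.

For real $e\in\Omega$, the Green function $G_e=-\log|\mu-e|+O(1)$ is positive and symmetric, vanishes on $\partial\Omega$, and is bounded at infinity. The harmonic measure $\omega_e$, with the two sides of each interval counted together, is the probability measure with density $\pi^{-1}\partial G_e/\partial\im\mu$. Every nonnegative harmonic function $U$ on $\Omega$ that is continuous on $\mathbb C$ satisfies $\int U\,d\omega_e\le U(e)$. See \cite[Chapters 3 and 4]{Ra}.

\end{document}
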